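\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[]{Contractible four-manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

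\begin{abstract}
We prove that every complete contractible Riemannian $4$-manifold with nonnegative Ricci curvature is homeomorphic to $\R^4$. This settles the four-dimensional case of a question of A.~Cucinotta, M.~Magnabosco and D.~Semola. The three-dimensional statement is due to R.~Schoen, S.-T.~Yau and G.~Liu, and the case of Euclidean volume growth to J.~An and S.~Yoon.
\end{abstract}

\maketitle

\section{Introduction}

By the soul theorem, a complete contractible manifold with nonnegative sectional curvature is diffeomorphic to Euclidean space. In dimension $3$, R.~Schoen and S.-T.~Yau \cite{SY} reached the same conclusion for $\Ric>0$, and G.~Liu \cite{Liu} for $\Ric\ge0$. The main point is to prove that the manifold is simply connected at infinity. They do so with area minimizing discs, which are hypersurfaces only in dimension $3$. A.~Cucinotta, M.~Magnabosco and D.~Semola \cite{CMS} recently gave another proof, based on the simplicial volume. They raised the question whether a contractible $(M^n,g)$ with $\Ric\ge0$ is simply connected at infinity for $n\ge4$, and observed that this was unknown even for Ricci-flat $4$-manifolds.

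\subsection{Main results}

We answer the question in dimension $4$.

\begin{theorem}\label{thm:main}
Let $(M^4,g)$ be a complete contractible Riemannian manifold with $\Ric\ge0$. Then $M$ is simply connected at infinity, and it is homeomorphic to $\R^4$.
\end{theorem}

In particular, the universal cover of a complete aspherical $4$-manifold with $\Ric\ge0$ is homeomorphic to $\R^4$.

\begin{remark}
J.~An and S.~Yoon \cite{AY} proved Theorem \ref{thm:main} for manifolds with Euclidean volume growth, confirming a conjecture of Semola. H.~Chen and L.~Ma \cite{CM} allow any volume growth, and obtain a diffeomorphism, under the stronger assumption that the second intermediate Ricci curvature is nonnegative. O.~Chodosh, D.~M\'aximo and A.~Mukherjee \cite{CMM} treated interiors of compact contractible $4$-manifolds with uniformly positive scalar curvature. We do not determine the smooth structure of $M$.
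\end{remark}

The proof starts by removing $3$-handles at infinity.

\begin{definition}
A compact smooth domain $\Omega\subset M^4$, possibly disconnected, is a \emph{ribbon domain} if there is an exhaustion $\Omega=\Omega_0\Subset\Omega_1\Subset\cdots$ of $M$ in which each domain is obtained from the previous one by attaching handles of index at most $2$.
\end{definition}

We say that $M$ has a \emph{cylindrical end} if the complement of a bounded open set is isometric to $N\times[0,\infty)$ with $N$ closed.

\begin{theorem}\label{thm:ribbon}
Let $(M^4,g)$ be as in Theorem \ref{thm:main}. Then $M$ has a cylindrical end or contains a ribbon domain.
\end{theorem}

\begin{remark}
Conclusions of this kind are classically obtained by smoothing a proper Busemann function, following H.~Wu \cite{Wu}. This is not enough here, since Busemann functions need not be proper even when $\Ric>0$, as shown by J.~Pan and G.~Wei \cite{PW}.
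\end{remark}

\subsection{Discussion of the key new ideas}

If the volume growth is at most quadratic along a sequence of radii, Theorem \ref{thm:ribbon} follows from an estimate of Chen and Ma for the spherical Busemann function. Otherwise the obstruction is a sequence of larger and larger closed hypersurfaces which are almost minimal outside a fixed compact set. We rule them out by bounding capacity with total mean curvature.

We then distinguish three cases, according to the least dimension of a blow-down of $M$. If it is at least $3$, weighted $\mu$-bubbles give ribbon domains whose boundaries carry positive scalar curvature. Here we follow the scheme of \cite{AY}, from which we borrow the use of outermost bubbles, three-convex functions and the Gerstenhaber--Rothaus theorem. The finiteness of exterior fundamental groups used there is replaced by an instanton obstruction, in the spirit of \cite{CMM}.

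In the other two cases we show that a counterexample has a covering of its end whose deck group $G$ is finite, simple and nonabelian. The slicing theorem of J.~Cheeger and A.~Naber implies that $G$ cannot be generated by short loops in a ball which almost splits $\R^2$. This excludes two-dimensional blow-downs.

One-dimensional blow-downs are the most delicate. The end may then contain long necks modelled on a collapsed Poincar\'e sphere, so there is no local contradiction. We place a $\mu$-bubble $Y$ in such a neck. If the second homology of $Y$ is spanned by spheres, a topological argument concludes. Otherwise D.~Stern's inequality gives an almost parallel harmonic $1$-form on $Y$. A priori this form could concentrate on a tiny part of $Y$. We prevent this by building the Bochner terms of harmonic charts, at the scale of the neck and at the scale of its collapsed fibers, into the weight of the bubble. An $L^1$ version of Reilly's formula then carries the form into the neck, where it provides the forbidden second splitting direction.

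\section{Preliminaries}

From now on $(M,g)$ is as in Theorem \ref{thm:main}. It is orientable and has one end. We fix $p\in M$ and set $r=d(p,\cdot)$, $B_R=B_R(p)$ and $V(R)=\vol B_R$. A \emph{domain} is a compact smooth submanifold of codimension zero. Its boundary has outer normal $\nu$, second fundamental form $\II=\nabla\nu$ and mean curvature $H=\tr\II$. We write $|Y|$ for the area of a hypersurface $Y$.

If $b$ is the Busemann function of a ray from $p$, then $\Delta b\ge0$. Testing with $\min\{(b+R)_+,2R\}\nabla b$ gives
\begin{equation}\label{eq:CY}
\int_{B_R}\phi\le2R\int_M|\nabla\phi|
\end{equation}
for every compactly supported $\phi\ge0$ of bounded variation. If every point of a set $E$ is within distance $s$ of a closed hypersurface $Y$, and $|H|\le1/s$ at the nearest points, the Heintze--Karcher inequality gives
\begin{equation}\label{eq:HK}
\vol E\le5s|Y|.
\end{equation}

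\subsection{Limit spaces}

We use the basic Cheeger--Colding theory \cite{CC} freely, including splitting maps and good cutoff functions. The dimension of a limit space is its essential dimension. The next two results are \cite[Theorems 1.7 and 1.10]{CM} and \cite[Theorem 1.1]{BD}.

\begin{theorem}[\cite{CM}]\label{thm:CM}
Let $R_i\to\infty$.
\begin{itemize}
\item[i)] If the $R_i$ define a blow-down of dimension $k$, there is $c>0$ such that $V(R_i)\ge c(R_i/s)^kV(s)$ for all large $i$ and $0<s\le R_i$.
\item[ii)] If $V(R_i)\le CR_i^2$, then $\hat b(x)=\lim_{R\to\infty}(R-d(x,\partial B_R))$ satisfies $\min_{\partial B_{R_i}}\hat b/R_i\to1$.
\end{itemize}
\end{theorem}

\begin{theorem}[\cite{BD}]\label{thm:BD}
An $\RCD(K,N)$ space of dimension $2$ is a topological surface, possibly with boundary.
\end{theorem}

By i) and compactness, if all blow-downs have dimension at least $k$, then
\begin{equation}\label{eq:growth}
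V(R)\ge c(R/s)^kV(s)\qquad\text{for }1\le s\le R.
\end{equation}

We also need two results for relatively compact balls in $4$-manifolds with $\Ric\ge0$. The \emph{Margulis lemma} \cite[Theorem 1]{KW} gives universal $\eps,C>0$ such that the image of $\pi_1(B_{\eps s}(x))$ in $\pi_1(B_s(x))$ has a nilpotent subgroup of index at most $C$. The \emph{slicing theorem} \cite[Theorem 1.23]{CN} gives, for every $\eps>0$, a $\delta>0$ with the following property. If $f:B_2(x)\to\R^2$ is a $\delta$-splitting map with $f(x)=0$, then for all $z$ in the unit disc outside a set of measure $\eps$, the level $f^{-1}(z)$ is nonempty, and for every $y\in f^{-1}(z)$ and $s\le1$ there is a matrix $A_{y,s}$ such that $A_{y,s}f$ is $\eps$-splitting on $B_s(y)$.

\subsection{Weighted bubbles}

Let $w=e^u$ and $h$ be smooth positive functions. Set
\[
P_w(\Omega)=\int_{\partial\Omega}w,\qquad\mathcal A(\Omega)=P_w(\Omega)-\int_\Omega hw,\qquad H_w=H+u_\nu.
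\]
In the metric $w^{2/3}g$ the perimeter is $P_w$ and the mean curvature is $w^{-1/3}H_w$. A domain is \emph{trapped} if $H_w\le h$ on its boundary. It is a \emph{stable bubble} if $H_w=h$ and the second variation of $\mathcal A$ is nonnegative. The next statement is the existence theorem for outermost horizons \cite{Eich,AEM}, for initial data whose tensor is a multiple of the metric.

\begin{theorem}\label{thm:outer}
Let $D$ be a domain with $H_w>h$ on $\partial D$. The union of all trapped domains in $\inte D$ is empty or is a stable bubble in $\inte D$.
\end{theorem}

Let $Y$ be a boundary component of a stable bubble. Taking the normal speed $w^{-1/2}\xi$ in the second variation, and using $\nabla^2u(\nu,\nu)=\Delta u-\Delta_Yu-Hu_\nu$, we get
\[
\int_Y\big|\nabla\xi+\tfrac12\xi\nabla_Yu\big|^2\ge\int_Y\big(|\II|^2+\Ric(\nu,\nu)+Hu_\nu+h_\nu-\Delta u\big)\xi^2.
\]
The choice $\xi=w^{-1/2}$ shows that
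\begin{equation}\label{eq:stab1}
\Delta w/w\ge h_\nu+hu_\nu\qquad\text{at some point of }Y.
\end{equation}
Let $R_Y$ be the scalar curvature of $Y$. The Gauss equation gives $2\Ric(\nu,\nu)\ge H^2-|\II|^2-R_Y$, and hence
\begin{equation}\label{eq:stab2}
\int_Y4|\nabla\xi|^2+R_Y\xi^2\ge\int_Y\Big(|\II|^2+h^2+2h_\nu+|\nabla u|^2-2\frac{\Delta w}{w}\Big)\xi^2.
\end{equation}

\subsection{Some low-dimensional topology}

Let $\mathsf P$ be the Poincar\'e homology sphere. We use three consequences of geometrization. Fundamental groups of closed $3$-manifolds are residually finite. A closed orientable $3$-manifold with positive scalar curvature is a connected sum of spherical space forms and copies of $S^1\times S^2$. A homology sphere with virtually nilpotent fundamental group is $S^3$ or $\mathsf P$.

\begin{theorem}[\cite{GR}]\label{thm:GR}
A system of $n$ word equations with coefficients in $U(d)$ has a solution in $U(d)$ if the matrix of exponent sums of the unknowns has rank $n$.
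\end{theorem}

\begin{theorem}[\cite{NST}]\label{thm:NST}
If $Z$ is a smooth homology cobordism between $\mathsf P$ and a homology sphere, then $\pi_1(\mathsf P)\to\pi_1(Z)$ is nontrivial.
\end{theorem}

Indeed, the homology cobordism invariant $r_0$ of \cite{NST} equals $1/120$ for one orientation of $\mathsf P$. It is proved there that a homology cobordism whose ends have finite $r_0$ carries an $SU(2)$ representation which is irreducible on both ends. The argument goes back to C.~Taubes.

\section{Existence of ribbon domains}

In this section we prove Theorem \ref{thm:ribbon}, in the more precise forms given by Propositions \ref{prop:buse} and \ref{prop:fast}.

\subsection{Three-convex functions}

A smooth function $f$ is \emph{strictly three-convex} if $\tr_P\nabla^2f>0$ for every tangent $3$-plane $P$. Its nondegenerate critical points have index at most $2$. Near a strictly mean convex boundary, $e^{\lambda s}$ is strictly three-convex for large $\lambda$, where $s$ is the outward signed distance. We call it a \emph{collar function}.

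A compact set $S$ is \emph{minimal at} $x\in S$ if no strictly three-convex function defined near $x$ has a local maximum on $S$ at $x$. If $\Ric\ge-C$, then
\begin{equation}\label{eq:dS}
\Delta d_S\le Cd_S
\end{equation}
in the viscosity sense, hence weakly, on any open set disjoint from $S$ whose nearest points in $S$ are minimal points. To see this, move a level set of a test function back along a shortest segment to $S$ and apply the Riccati inequality; see \cite{White}.

The next lemma is a version of dualities due to Gromov \cite{Gromov} and Harvey--Lawson \cite{HL}. It holds for any metric.

\begin{lemma}\label{lem:HB}
Let $\Gamma\subset\inte D$ be domains, with $\Gamma$ empty or strictly mean convex. Assume that every compact $S\subset D\setminus\inte\Gamma$ which is minimal at all points of $S\setminus\partial\Gamma$ lies in $\partial\Gamma$. Then $D\setminus\inte\Gamma$ carries a strictly three-convex function. If $D$ is strictly mean convex, it is obtained from $\Gamma$ by attaching handles of index at most $2$.
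\end{lemma}

\begin{proof}
Let $\mathcal C$ be the cone of smooth $f\ge0$ on $D\setminus\inte\Gamma$ vanishing on $\partial\Gamma$. Suppose that no $f\in\mathcal C$ is strictly three-convex. By Hahn--Banach there is a nonzero positive measure $\mu$ on the bundle of $3$-planes with $\int\tr_P\nabla^2f\,d\mu\le0$ for all $f\in\mathcal C$. Let $S$ be the projection of its support.

Suppose that a strictly three-convex $\phi$ has a local maximum on $S$ at $x\notin\partial\Gamma$. We may assume that the maximum is strict. Take $\chi$ smooth and convex, vanishing exactly on $(-\infty,0]$. For small $\delta$, a localization of $\chi(\phi-\phi(x)+\delta)$ violates the inequality. Hence $S\subset\partial\Gamma$, and now a collar function violates it.

So some $f\in\mathcal C$ is strictly three-convex. After a perturbation, $\partial\Gamma$ is its zero set and is a regular level. A regularized maximum with a steep collar function of $\partial D$ makes $\partial D$ the top level. A Morse perturbation completes the proof.
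\end{proof}

\begin{proposition}\label{prop:outer}
Let $\Omega$ be the possibly empty bubble of Theorem \ref{thm:outer}. Then $P_w(\Omega)\le P_w(E)$ whenever $\Omega\subset E\subset D$, and $D$ is obtained from $\Omega$ by attaching handles of index at most $2$.
\end{proposition}

\begin{proof}
Compare \cite[Section 5]{AY}. Changing the metric, we may take $w=1$. Both $\partial\Omega$ and $\partial D$ are barriers, so a minimizer of $\mathcal A$ among sets between $\Omega$ and $D$ is smooth with $H=h$. It therefore equals $\Omega$, which proves the first claim.

Let $\Gamma$ be $\Omega$ minus a thin collar. It is strictly mean convex because $h>0$. Let $S$ be as in Lemma \ref{lem:HB}. A collar function shows that $S$ misses $\partial D$. By \eqref{eq:dS}, for small $t$ we have $\Delta d_S<h$ on $\{0<d_S<2t\}\setminus\Omega$. Minimize $\mathcal A$ among subsets of $D$ containing $\Omega\cup\{d_S\le t\}$. The divergence theorem for $\nabla d_S$ shows that the minimizer contains $\{d_S<2t\}$. It does not touch the new obstacle, so it is trapped. Hence $S\subset\Omega$, and a collar function gives $S\subset\partial\Gamma$. Lemma \ref{lem:HB} applies.
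\end{proof}

\subsection{Busemann functions}

Let $b$ be the Busemann function of a ray from $p$, or $b=\hat b$. For $t>0$ let $U_t$ be the component of $\{b<t\}$ containing $p$.

\begin{proposition}\label{prop:buse}
Assume that $M$ has no cylindrical end and that all the $U_t$ are bounded. For $0<\delta<\min\{t,1\}$ there is a connected, strictly mean convex ribbon domain $D$ with $U_{t-\delta}\subset D\subset U_{t+\delta}$, built from handles of index at most $2$. It can be chosen to minimize perimeter among its supersets in any prescribed ball.
\end{proposition}

\begin{proof}
No nonempty compact set $S$ is minimal at all of its points. Otherwise $d_S$ is superharmonic off $S$ by \eqref{eq:dS}. By the maximum principle it agrees, on the unbounded component of $M\setminus S$, with the Busemann function of a ray realizing the distance from $S$. It is then harmonic with parallel gradient, and the end is cylindrical. By Lemma \ref{lem:HB}, every domain carries a strictly three-convex function $f_0$.

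From every $x$ issues a ray $\sigma$ along which $b$ grows at unit rate. The functions $b(x)+T-d(\cdot,\sigma(T))$ support $b$ from below at $x$. Their Hessians at $x$ annihilate $\dot\sigma(0)$, have trace at least $-3/T$, and are bounded below locally uniformly in $x$. So on a given domain, for large $\lambda$ and every $\eps>0$, the function $e^{\lambda b}+\eps f_0$ is strictly three-convex in the support sense. By the Greene--Wu smoothing theorem \cite{Wu}, $e^{\lambda b}$ is a uniform limit there of strictly three-convex Morse functions $F$.

Take such an $F$ on a large domain containing $U_{t+1}$. Let $D$ be the component containing $p$ of a regular sublevel $\{F\le c\}$ with $c$ close to $e^{\lambda t}$. The minimizing property holds because $\dv(\nabla F/|\nabla F|)>0$ off the critical points.

Let $S\subset M\setminus\inte D$ be compact and minimal off $\partial D$. Approximating on a domain containing $S$, we see that $b\le t+\delta$ on $S$. So $S\setminus U_{t+1}$ is compact and everywhere minimal, hence empty. Then $F\le c$ on $S$, and $S\setminus D$ is empty for the same reason. Thus Lemma \ref{lem:HB} applies to $D$ and any larger domain of the same kind, and $D$ is a ribbon domain.
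\end{proof}

\subsection{Superquadratic volume growth}

Capacity was estimated through the inverse mean curvature flow in \cite{BM}. The following version does not require a proper flow to exist.

\begin{lemma}\label{lem:cap}
For every domain $\Omega$ with boundary $Y$ and every $\rho_0>0$, there is a compactly supported Lipschitz function $\phi:M\to[0,1]$, equal to $1$ on $\Omega$, with
\[
\int_M|\nabla\phi|\le3|Y|,\qquad\int_{B_{\rho_0}}|\nabla\phi|^2\le8\int_YH_++1.
\]
\end{lemma}

\begin{proof}
We may enlarge $\rho_0$. Fix a large integer $N$. As in the proof of \cite[Theorem 3.1]{HI}, increase the metric outside $B_{8^{N+1}\rho_0}$ so that a bounded open set becomes complete with conical ends. By \cite[Lemmas 3.4 and 3.5]{HI}, for small $\eps$ there is a smooth solution $f\ge-\eps$ of
\[
\dv X=q,\qquad X=\nabla f/q,\qquad q=(|\nabla f|^2+\eps^2)^{1/2},
\]
on a fixed bounded region surrounding $\Omega$, with $f=0$ on $Y$ and $f\ge2$ on the outer boundary.

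Put $\phi=(1-f)_+^3$, extended by $1$ on $\Omega$, and $a=3(1-f)_+^2$. Then $\nabla\phi=-a\nabla f$, $\phi\le a/2$ and $a\le4$. Integrating $\dv(\phi X)$ gives $\int aq\le2|Y|+O(\eps)$. This proves the first estimate in the larger metric, hence in $g$.

The tensor $\nabla X=q^{-1}(I-X\otimes X)\nabla^2f$ is the product of a nonnegative and a symmetric matrix. So $J=qX-\nabla_XX$ satisfies, where the metric is unchanged,
\[
\dv J=q^2-\tr(\nabla X\circ\nabla X)-\Ric(X,X)\le q^2.
\]
Moreover $\langle J,\nu\rangle=|X|^2H$ on $Y$, and $\langle J,\nabla f\rangle=|\nabla f|^2+\eps^2X(1/q)$.

Choose $\rho=8^j\rho_0$ with $1\le j\le N$ such that $e:=\int_{B_{4\rho}\setminus B_{\rho/2}}|\nabla\phi|\le3|Y|/N$. Let $\zeta$ be a good cutoff between $B_\rho$ and $B_{2\rho}$, so that $\int|\nabla^2\zeta|^2\le CV(\rho)\rho^{-4}$. Multiply $\dv J\le q^2$ by $\zeta\phi$ and integrate by parts. The term containing $\eps^2X(1/q)$ is $O(\eps)$ after a further integration by parts. We get
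\[
\frac12\int\zeta a|\nabla f|^2\le\int_YH_++\int\phi\langle J,\nabla\zeta\rangle+O(\eps).
\]
Since $\int\phi\langle\nabla_XX,\nabla\zeta\rangle=-\int\big(\phi\nabla^2\zeta(X,X)+\dv(\phi X)\langle X,\nabla\zeta\rangle\big)$, the middle term is at most $\int\phi|\nabla^2\zeta|+C|Y|/\rho$. The Sobolev--Poincar\'e inequality on balls of radius $\rho/4$, with \eqref{eq:CY} to bound the averages, gives
\[
\int_{B_{2\rho}\setminus B_\rho}\phi^2\le CV(\rho)\Big(\frac{\rho e}{V(\rho)}\Big)^{4/3}+C\frac{\rho^2|Y|^2}{V(\rho)}.
\]
As $V(\rho)\le C\rho^4$, we obtain $\int\phi|\nabla^2\zeta|\le Ce^{2/3}+C|Y|/\rho$. Take $\rho_0$ and $N$ large, then $\eps$ small, and replace $\phi$ by $\min\{\phi,1\}$.
\end{proof}

\begin{proposition}\label{prop:fast}
Assume that no blow-down has dimension $1$ and that $V(R)/R^2\to\infty$. Let $w$ be bounded between positive constants with $|\nabla w|=O(r^{-7/4})$, and let $0<h=O(r^{-5})$. If there is a trapped domain, then the union $\Omega_h$ of all trapped domains in $M$ is a stable bubble and a ribbon domain.
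\end{proposition}

\begin{proof}
\textbf{Step 1: barriers.} Given a domain $K$, choose $h'>h$ with $h'=O(r^{-5})$ and $h'>H_w$ on $\partial K$. Let $E$ minimize the functional associated with $h'$ among sets between $K$ and a domain containing $B_{4\rho}$. As $h'$ is integrable, $P_w(E)$ is bounded independently of $\rho$. Since $V(\rho)/\rho\to\infty$, for large $\rho$ the boundary of $E$ misses $B_{2\rho}\setminus B_{\rho/2}$ by \eqref{eq:HK}. Then $E$ misses $\partial B_\rho$ by \eqref{eq:CY}. So $D=E\cap B_\rho$ is a domain containing $K$, with $H_w=h'>h$. It minimizes $P_w$ among its supersets in $B_{4\rho}$.

\textbf{Step 2: a uniform bound.} Let $\Omega\subset D$ be the bubble of Theorem \ref{thm:outer}, let $Y=\partial\Omega$ and $R=\max_\Omega r$. Suppose that $R\to\infty$ along a sequence of choices of $K$. By Proposition \ref{prop:outer} and submodularity of the perimeter, $\Omega$ minimizes $P_w$ among its supersets in $B_{4R}$. Hence $|Y\cap B_s|\le CV(s)/s$ for $s\le2R$. By \eqref{eq:HK} near a farthest point, $|Y|\ge cV(R)/R$. Using \eqref{eq:growth} with $k=2$ and $V(R)/R^2\to\infty$, we find
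\[
\int_YH_+\le C\sum_{1\le2^j\le2R}\frac{V(2^j)}{4^j}\,2^{-3j/4}=o\Big(\frac{V(R)}{R^2}\Big).
\]
Apply Lemma \ref{lem:cap} with $\rho_0=LR$. By \eqref{eq:CY} and \eqref{eq:growth}, the average of $\phi$ on $B_{LR}$ is at most $C/L$. Fix $L$ so that it is at most $1/4$. By the Poincar\'e inequality, $\phi'=(2\phi-1)_+$ satisfies
\[
\int_{B_{2R}}\big(\phi'+R|\nabla\phi'|\big)=o(V(R)).
\]
Cutting $\phi'$ off in $B_{2R}\setminus B_R$ and using the coarea formula, we find a superset of $\Omega$ in $B_{2R}$ with perimeter $o(V(R)/R)$. This is a contradiction.

\textbf{Step 3.} Every trapped domain lies in some $D$. So $\Omega_h$ is bounded, and it is a stable bubble by Theorem \ref{thm:outer}. Choose $h=h_0<h_1<\cdots$ with the same decay, such that the $\Omega_{h_j}$ exhaust $M$. Proposition \ref{prop:outer} for $h_j$ and $D=\Omega_{h_{j+1}}$ provides the required handles.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ribbon}}

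One-dimensional blow-downs produce separating necks.

\begin{lemma}\label{lem:neck}
Let $R_i\to\infty$ define a blow-down of dimension $1$. Let $\gamma$ be a ray from $p$ with Busemann function $b$, and let $0<\theta\le1/200$. There are $s_i=o(R_i)$ such that a subsequence of $(M,s_i^{-2}g,\gamma(R_i))$ converges to $\R\times K$, where $K$ is compact with $0<\operatorname{diam}K\le2\theta$. The functions $(b-R_i)/s_i$ converge to the coordinate of $\R$. For fixed $t$ and large $i$, the ball of radius $10\theta s_i$ about $\gamma(R_i+ts_i)$ separates $p$ from infinity.
\end{lemma}

\begin{proof}
Let $s_i$ be the largest $s\le R_i/2$ such that $\overline B_s(\gamma(R_i))$ contains a point at distance at least $\theta s$ from $\gamma$. The blow-down is a line or a half-line, so $s_i=o(R_i)$. The rescaled rays converge to a line, and the limit splits. By the choice of $s_i$, the factor $K$ has radius $\theta$ about its base point. The limit of the Busemann functions is $1$-Lipschitz and agrees with the coordinate on this line, hence everywhere. Each of the stated balls contains a regular level of a splitting function. This closed hypersurface bounds in $M$ and has intersection number one with $\gamma$, so it separates $p$ from infinity.
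\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ribbon}]
Assume that the end is not cylindrical. If a blow-down has dimension $1$, Proposition \ref{prop:buse} applies by Lemma \ref{lem:neck}. If $\liminf V(R)/R^2<\infty$, it applies to $\hat b$ by Theorem \ref{thm:CM}. Otherwise use Proposition \ref{prop:fast}, with $w=1$ and $h$ large near $p$.
\end{proof}

\section{The topology of ribbon domains}

This section does not use the metric. Let $\Omega$ be a ribbon domain, with exhaustion $(\Omega_j)$, and put $E=M\setminus\inte\Omega$. Every $\Omega_j$ is a ribbon domain too.

\begin{lemma}\label{lem:hom}
We have $H_2(\Omega)=0$, and $H_1(\partial\Omega)\to H_1(\Omega)$ is an isomorphism of torsion-free groups. The exterior $E$ is connected with $H_1(E)=0$, and each component of $\Omega$ has connected boundary. Every loop in $E$ can be homotoped in $E$ out of any compact set.
\end{lemma}

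\begin{proof}
For large $j$ the inclusion $\Omega\to\Omega_j$ is null-homotopic. Since $H_k(\Omega_j,\Omega)=0$ for $k\ge3$, we get $H_2(\Omega)=H_3(\Omega)=0$, with arbitrary coefficients. The universal coefficient theorem, Alexander duality and Mayer--Vietoris give all claims but the last. For the last, note that $\Omega_j\setminus\inte\Omega$ is built from $\partial\Omega_j$ with handles of index at least $2$.
\end{proof}

A \emph{sequence of cross-sections} is a sequence of bounded connected open sets $C_i$ which separate $p$ from infinity and eventually avoid each compact set.

\begin{lemma}\label{lem:cross}
Let $\pi_1(E)\to G$ be onto and let $(C_i)$ be a sequence of cross-sections. Every finitely generated subgroup of $G$ is conjugate into the image $G_i$ of $\pi_1(C_i)$ for large $i$. If $G$ is simple and the $G_i$ have solvable subgroups of bounded index, then $G$ is finite, and $G_i=G$ for large $i$.
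\end{lemma}

\begin{proof}
Each $C_i$ contains a connected closed hypersurface $Y_i$ bounding a domain $D_i$, and $D_i$ eventually contains any compact set. Let $\tilde E$ be the $G$-cover of $E$. Since loops can be pushed to infinity, every component of the preimage of $Y_i$ separates $\tilde E$, and the preimage of $M\setminus D_i$ is connected. Hence each component of the preimage of $D_i\cap E$ contains exactly one component of the preimage of $Y_i$. So $\pi_1(Y_i)$ and $\pi_1(D_i\cap E)$ have the same image in $G$. This proves the first claim.

Under the additional assumption, there is $N$ such that every finitely generated subgroup of $G$ maps to the symmetric group $S_N$ with solvable kernel. By compactness, $G$ maps to $S_N$ with locally solvable kernel. By Mal'cev's theorem, a locally solvable simple group has prime order. So $G$ is finite.
\end{proof}

\begin{lemma}\label{lem:simple}
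If $M$ contains a ribbon domain and is not simply connected at infinity, then the fundamental group of the exterior of some ribbon domain has a nonabelian simple quotient.
\end{lemma}

\begin{proof}
Some $\pi_1(M\setminus\Omega_j)$ is nontrivial. It is perfect by Lemma \ref{lem:hom}. By van Kampen's theorem it is normally generated by finitely many elements, so it has a maximal proper normal subgroup.
\end{proof}

Items i) and iii) below follow \cite[Section 6]{AY}.

\begin{proposition}\label{prop:top}
Assume that the components of $\partial\Omega$ have the form $\Sigma_l\,\#\,k_l(S^1\times S^2)$, where the $\Sigma_l$ are homology spheres. Then:
\begin{itemize}
\item[i)] each map $\pi_1(\Sigma_l)\to\pi_1(E)$ is injective;
\item[ii)] no $\Sigma_l$ has a summand $\pm\mathsf P$;
\item[iii)] if every $\Sigma_l$ is $S^3$, and $\pi_1(\partial\Omega')\to\pi_1(\Omega')$ is onto for every component $\Omega'$ of $\Omega$, then $E$ is simply connected.
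\end{itemize}
\end{proposition}

\begin{proof}
Take $j$ so large that $\Omega$ is null-homotopic in a component $D$ of $\Omega_j$. Cancel the $0$-handles of $(D,\Omega)$, and add to $\Omega$ a minimal family of $1$-handles joining its components. This does not change the fundamental group of the exterior. So we may assume that $\Omega$ is connected, that $\partial\Omega=\Sigma\,\#\,k(S^1\times S^2)$, and that $D$ is obtained with $m$ one-handles and $n$ two-handles. Then
\[
\pi_1(D\cap E)=(\pi_1(\Sigma)*F_{k+m})/\langle\!\langle r_1,\dots,r_n\rangle\!\rangle,
\]
where $F_{k+m}$ is free. By Lemma \ref{lem:hom} for $\Omega$ and $D$, the exponent vectors of $r_1,\dots,r_n$ are part of a basis of $\Z^{k+m}$.

By Theorem \ref{thm:GR}, every finite-dimensional unitary representation of $\pi_1(\Sigma)$ extends to $\pi_1(D\cap E)$. Since $\pi_1(\Sigma)$ is residually finite and $j$ is arbitrary, i) follows.

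For ii), attach $k$ three-handles to $\Omega$ so that the boundary becomes $\Sigma$, and take the interior connected sum with $m$ copies of $S^1\times S^3$. Perform surgery on loops representing $r_1,\dots,r_n$, and on further loops completing them to a basis of first homology. The resulting manifold $Z$ has $H_1(Z)=0$ and $\chi(Z)=(1-k)-k-2m+2(k+m)=1$. So it is a homology ball. The map $\pi_1(\Sigma)\to\pi_1(Z)$ factors through $\pi_1(\Omega)\to\pi_1(D)$, and is trivial. If $\Sigma=\pm\mathsf P\,\#\,\Sigma'$, attaching one more $3$-handle gives a homology cobordism contradicting Theorem \ref{thm:NST}.

In iii), the surjection $F_k=\pi_1(\partial\Omega)\to\pi_1(\Omega)$ is an isomorphism on $H_1$, and $H_2(\pi_1(\Omega))=0$. By Stallings' theorem \cite{Stallings} it induces isomorphisms on all lower central quotients. Free groups are residually nilpotent, so it is an isomorphism. Van Kampen's theorem gives $\pi_1(E)\cong\pi_1(M)=1$.
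\end{proof}

\section{Blow-downs of dimension at least three}

\begin{proposition}\label{prop:three}
If every blow-down has dimension at least $3$, then $M$ is simply connected at infinity.
\end{proposition}

\begin{proof}
Let $\rho$ be smooth and comparable to $1+r$, with $|\nabla\rho|\le2$. The Green function is comparable to $\int_{d(x,y)}^\infty t\,dt/\vol B_t(x)$ by \cite{LY}. Summing over dyadic annuli and using \eqref{eq:growth} with $k=3$, we see that the Green potential $v$ of $\rho^{-11/4}$ is comparable to $\rho^{-3/4}$. The gradient estimate for the Poisson equation gives $|\nabla v|\le C\rho^{-7/4}$.

Let $K$ be a domain, and let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,5]$ and to $1$ on $[10,\infty)$. Set
\[
w=v+a,\qquad h=\Lambda v^{3/2}\chi(v/a).
\]
Fix $\Lambda$ so that $H_w<h$ on $\partial K$ for all small $a>0$. We claim that, for small $a$ and every unit vector $\nu$,
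\begin{equation}\label{eq:psc}
\tfrac13(h-u_\nu)^2+h^2+2h_\nu+u_\nu^2-2\Delta w/w>0.
\end{equation}
Where $v\ge10a$ we have $h_\nu=\kappa hu_\nu$ with $3/2\le\kappa\le33/20$. The first four terms add up to $\frac43(h^2+u_\nu^2)+(2\kappa-\frac23)hu_\nu\ge0$. Where $5a\le v\le10a$, the function $\rho$ is large, $|\nabla h|\le C\Lambda\rho^{-17/8}$ and $-\Delta w/w\ge c\rho^{-2}$. Elsewhere $h=0$. This proves the claim. Adding a small multiple of $\rho^{-5}$ makes $h$ positive and preserves \eqref{eq:psc}.

By Proposition \ref{prop:fast}, $\Omega=\Omega_h\supset K$ is a ribbon domain and a stable bubble. As $|\II|^2\ge(h-u_\nu)^2/3$, the inequalities \eqref{eq:stab2} and \eqref{eq:psc} show that the conformal Laplacian of $\partial\Omega$ is positive. Since $H_1(\partial\Omega)$ is torsion-free, the components of $\partial\Omega$ are connected sums of copies of $\pm\mathsf P$ and $S^1\times S^2$. By Proposition \ref{prop:top} ii), $\pm\mathsf P$ does not occur.

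Now apply Proposition \ref{prop:outer} with $D=\Omega$ and with $h$ replaced by a small constant. The bubble is empty by \eqref{eq:stab1}, because $\Delta w<0$. So $\Omega$ is built from handles of index at most $2$, and the boundary of each component surjects on its fundamental group. By Proposition \ref{prop:top} iii), $M\setminus\Omega$ is simply connected.
\end{proof}

\section{Blow-downs of dimension two}

This section is devoted to the following statement.

\begin{proposition}\label{prop:two}
If $M$ contains a ribbon domain and has a blow-down of dimension $2$, then $M$ is simply connected at infinity.
\end{proposition}

\subsection{Short loops in almost split balls}

\begin{lemma}\label{lem:slice}
For every finite nonabelian simple group $G$ there is $\eps_G>0$ with the following property. Let $N^4$ have $\Ric\ge0$, let $B_4(x)\subset N$ be relatively compact, and let $f:B_2(x)\to\R^2$ be an $\eps_G$-splitting map. Then no homomorphism $\pi_1(N,x)\to G$ sends the loops of length at most $\eps_G$ to a generating set.
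\end{lemma}

\begin{proof}
Take counterexamples with errors tending to $0$, and pass to the $G$-covers. The maps lift to $G$-invariant splitting maps $f_i$, by the covering lemma \cite[Lemma 1.6]{KW}. The orbits of the base points shrink. By the maximal inequality, we can move the base points by $o(1)$ so that $f_i$ is $o(1)$-splitting at all scales up to $1$ around them. Rescale so that their orbits have diameter $1$.

A subsequence converges to $\R^2\times Z$, with $Z$ an $\RCD(0,2)$ space. The group $G$ acts trivially on $\R^2$ and nontrivially, hence effectively, on $Z$. Spaces of dimension at most $1$ have solvable isometry groups. So the convergence is noncollapsed, and $Z$ is an Alexandrov surface of nonnegative curvature \cite{LS}. Finite groups acting effectively on such a surface are solvable, unless it is $S^2$ or $\R\mathrm P^2$. Thus $Z$ is compact and some $g\in G\setminus\{1\}$ has a fixed point.

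By the slicing theorem and Sard's theorem, there are compact regular levels $S_i=f_i^{-1}(z_i)$ near the base points and $L_i\to\infty$ such that $A_{y,s}f_i$ is $o(1)$-splitting on $B_s(y)$ for all $y\in S_i$ and $s\le L_i$. Any limit at points $y_i\in S_i$ and scales $s_i\le1$ is a product $\R^2\times Z'$, in which $S_i$ subconverges to a closed set $S\subset\{0\}\times Z'$.

We claim that $S=\{0\}\times Z'$. Call $(y,s)\in S_i\times(0,1]$ \emph{bad} if some $y'\in B_s(y)$ satisfies $d(y',S_i)\ge s/2$ and $|A_{y,s}(f_i(y')-z_i)|\le s/10$. Since $S_i$ is a compact regular level, for each $i$ the bad radii are bounded away from $0$. If a point of $\{0\}\times Z'$ has distance at least $\delta\le1$ from $S$, then a shortest segment from it to $S$ yields bad pairs of radius $\delta s_i$ for large $i$. It therefore suffices to exclude bad pairs. If they exist, choose them with $s_i$ less than twice the infimum. In the limit some point of $\{0\}\times Z'$ has distance at least $2/5$ from $S$. We obtain bad pairs of radius $2s_i/5$, a contradiction.

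By the claim, $s_i=\min_{y\in S_i}d(y,gy)>0$ tends to $0$. Rescale by $s_i$ at minimum points. The limit $\R^2\times Z'$ has Euclidean volume growth, so $Z'$ is homeomorphic to a plane or a half-plane. By the claim, $g$ moves every point of $Z'$ by at least $1$. But a periodic homeomorphism of a plane or a half-plane has a fixed point.
\end{proof}

\subsection{Proof of Proposition \ref{prop:two}}

Suppose not, and let $G$ be the simple group given by Lemma \ref{lem:simple}. Let $(M,g_i,p)\to(X,x)$ be the blow-down. By Theorem \ref{thm:BD}, the frontier of a small disc or half-disc around $x$ is a circle or an arc $\sigma$ separating $x$ from infinity. We study the covering along $\sigma$. For flat sectors, a related argument appears in \cite{CM}.

Let $\zeta_i$ be good cutoffs, supported in a fixed annulus about $p$ for $g_i$, and equal to $1$ on the region approximating a neighbourhood of $\sigma$. Let $N_i$ be the corresponding component of $\{\zeta_i>0\}$, with metric $\zeta_i^{-2}g_i$ and measure $\zeta_i^{-2}\vol_{g_i}$. It is complete. As $|\nabla\zeta_i|+|\Delta\zeta_i|\le C$, the time change formula of \cite{Sturm} shows that $N_i$ is an $\RCD(-C,5)$ space. Let $\tilde N_i$ be a component of its $G$-cover. A subsequence converges equivariantly to $(\tilde X,\mathsf H)$, with base points $\tilde x_i$ over points approaching $\sigma$. The group $\mathsf H$ is a Lie group \cite{Sosa}.

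As in \cite{FY}, fix a small $\delta>0$, and let $F_i$ be generated by the deck transformations moving every point of $B_{1/\delta}(\tilde x_i)$ by at most $\delta$. Limits of these generators lie in the identity component of $\mathsf H$. So decreasing $\delta$ does not change $F_i$ for large $i$. Consequently every convergent sequence of deck transformations eventually normalizes $F_i$. The limit $\mathsf H'$ of the $F_i$ is open and normal in $\mathsf H$, and a sequence with limit in $\mathsf H'$ eventually lies in $F_i$. By the Margulis lemma, the $F_i$ have nilpotent subgroups of bounded index.

The space $\hat X=\tilde X/\mathsf H'=\lim\tilde N_i/F_i$ is $\RCD(-C,5)$, and the discrete group $\mathsf D=\mathsf H/\mathsf H'$ acts properly on it. Near $\sigma$ the quotient is locally isometric to $X$. Around a point with locally minimal isotropy the quotient map is a local isometry, so $\hat X$ has dimension $2$. By Theorem \ref{thm:BD} it is a surface, and $\hat X/\mathsf D$ is a $2$-orbifold. Move $\sigma$ slightly so that it avoids the cone points and corners. A component of its preimage is then a $1$-manifold. Its stabilizer $\mathsf D_\sigma$ is cyclic or dihedral modulo the finite kernel of the action on $\hat X$.

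Let $C_i\subset M$ be connected open sets approximating a thin neighbourhood of $\sigma$. They form a sequence of cross-sections. The image $G_i$ of $\pi_1(C_i)$ is generated by loops of bounded length, whose limits project to $\mathsf D_\sigma$. Approximate a finite generating set of $\mathsf D_\sigma$ by deck transformations. For large $i$ these satisfy a finite set of defining relations modulo $F_i$. Hence $G_iF_i/F_i$ is a subquotient of $\mathsf D_\sigma$, and the $G_i$ have solvable subgroups of bounded index.

By Lemma \ref{lem:cross}, $G$ is finite and $G_i=G$. So $\mathsf H$ is a quotient of $G$. If $\mathsf H=G$, then $F_i$ and $\mathsf H'$ are trivial, and $G$ is a subquotient of a cyclic or dihedral group, which is absurd. Hence $\mathsf H$ is trivial and the orbits shrink. This contradicts Lemma \ref{lem:slice} in a small ball around a regular point of $X$ near $\sigma$. \qed

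\section{Blow-downs of dimension one}

It remains to prove the following.

\begin{proposition}\label{prop:one}
If $M$ has a blow-down of dimension $1$ and no cylindrical end, then $M$ is simply connected at infinity.
\end{proposition}

Suppose not. By Theorem \ref{thm:ribbon} and Lemma \ref{lem:simple}, there are a ribbon domain $\Omega_*$ and a nonabelian simple quotient $G$ of $\pi_1(M\setminus\Omega_*)$. The balls in Lemma \ref{lem:neck} are cross-sections. By the Margulis lemma and Lemma \ref{lem:cross}, $G$ is finite.

We work in the rescaled metrics of Lemma \ref{lem:neck} and omit the index $i$. At any fixed position of $\gamma$ in the neck, $G$ is generated by loops of length at most $30\theta$. Since $G$ is finite and perfect, we can fix $\theta$ so small that
\begin{equation}\label{eq:comm}
\text{$G$ is generated by commutators of loops of length at most $\eps_G/4$.}
\end{equation}
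The $G$-covers of the necks converge to $\R\times\tilde K$ with $\tilde K/G=K$. If $K$ had dimension $1$, then $G$ would act trivially on $\tilde K$, contradicting Lemma \ref{lem:slice} near a regular point. So $K$ has dimension at least $2$.

Let $\tau$ be a harmonic $o(1)$-splitting function on the ball of radius $100$, converging to the coordinate of $\R$, with $|\nabla\tau|\le1+o(1)$. Sublevel sets of $\tau$ are understood to include the bounded part of $M$ behind the neck. Let $\Phi$ be the flux of $\nabla\tau$ through the neck. Then $\vol\{s<\tau<t\}=(t-s+o(1))\Phi$, and most levels of $\tau$ have area $(1+o(1))\Phi$. Note that $\Phi$ may tend to $0$.

We shall choose parameters in the order $\Lambda,\eta,\eps,i,\delta,\delta'$. Constants $C_0,c_0$ depend only on the limit neck, $C,c$ also on $\Lambda$, and $C_\eta,c_\eta$ also on $\eta$.

\subsection{Charts at two scales}

\begin{lemma}\label{lem:charts}
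Given $\eta>0$, there are $r_0,\sigma>0$ such that for large $i$ the following holds. There are two families of balls $B_{r_j}(x_j)$, the \emph{large} ones with $r_j=r_0$ and the \emph{small} ones with $r_j=\sigma\Phi$. The balls $B_{10r_j}(x_j)$ lie in $\{|\tau|<3\}$ and have overlap at most $C_0$. They carry harmonic maps $f_j$ with $|\nabla f_j|\le C_0$, with values in $\R^3$ for the large balls and in $\R^4$ for the small ones. Outside a closed set of volume at most $\eta\Phi$, every point of $\{|\tau|\le2\}$ lies in a ball of each family for which the Gram matrix of $\nabla f_j$ at that point is within $1/100$ of the identity.
\end{lemma}

\begin{proof}
As $\R\times K$ has dimension at least $3$, for small $r_0$ most points are centers of balls of radius $10r_0$ carrying a $\xi$-splitting map to $\R^3$, with $\xi$ as small as we wish. A maximal $r_0$-separated set of such points gives the large balls.

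Fix one of them, with its map $f$. By the maximal inequality, $f$ is $\sqrt\xi$-splitting at all scales up to $8r_0$ around every point $x$ of this ball, except for a fraction $C_0\sqrt\xi$. For such $x$ let $s(x)>0$ be the largest $s\le2r_0$ for which some $y$ with $d(x,y)=s$ satisfies $|f(y)-f(x)|\le s/2$. At that scale the ball is close to a ball in a product $\R^3\times Z$ with $Z$ of definite size. By compactness and volume convergence, $\vol B_{s(x)}(x)\ge c_0s(x)^4$ if $\xi$ is small.

Take a Vitali subfamily of the balls $B_{s(x)}(x)$ with $s(x)\le\sigma_1\Phi$. By the definition of $s(x)$, the corresponding balls $B_{s(x)/2}(f(x))\subset\R^3$ are disjoint. So $\sum s(x)^3\le C_0$, and the set $\{s(x)\le\sigma_1\Phi\}$ has volume at most $C_0\sum s(x)^4\le C_0\sigma_1\Phi$.

Choose $\sigma_1$ small in terms of $\eta$ and $r_0$. By Bishop--Gromov, the balls of radius $\sigma_1\Phi$ around most points are uniformly noncollapsed. By compactness and the almost everywhere regularity of noncollapsed limits, for $\sigma\ll\sigma_1$ most points are centers of balls of radius $10\sigma\Phi$ carrying a $\xi$-splitting map to $\R^4$. A maximal separated set gives the small balls.
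\end{proof}

Let $\mathcal Z$ be the union of the exceptional set with $\{|\nabla\tau|\le1/2,\ |\tau|\le20\}$. For large $i$ it has volume at most $2\eta\Phi$. Take a smooth majorant of $\eta^{-1/5}1_{\mathcal Z}$ whose normalized $L^5$ norm is at most $C_0$, and let $\psi$ be its Dirichlet potential on the ball of radius $50$. Since $5>4$, the Green function estimates give $|\psi|+|\nabla\psi|\le C_0$ on $\{|\tau|\le20\}$. Let $\zeta_j$ be good cutoffs between $B_{2r_j}(x_j)$ and $B_{4r_j}(x_j)$, and set
\[
v_0=\psi-\sum_jr_j^2\zeta_j^2|\nabla f_j|^2,\qquad W=\sum_jr_j^2\zeta_j^2|\nabla^2f_j|^2.
\]
By Bochner's formula, on $\{|\tau|\le20\}$ we have
\begin{equation}\label{eq:v0}
|v_0|\le C_0,\qquad|\nabla v_0|^2\le C_0(1+W),\qquad-\Delta v_0\ge W+\eta^{-1/5}1_{\mathcal Z}-C_0.
\end{equation}
It is important that $C_0$ does not depend on $\eta$.

\subsection{A bubble in the neck}

By Proposition \ref{prop:buse}, there is a strictly mean convex ribbon domain $D$ with boundary in $\{|\tau-18|<1/2\}$ and $|\partial D|\le(1+o(1))\Phi$. It contains the part of $M$ behind the neck, because $b$ is subharmonic.

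We fix some auxiliary functions. Let $Q(t)=t-t^2/100$. Let $k$ be smooth and nonincreasing, with $k=2$ for $t\le-1$, $k=0$ for $t\ge1$ and $|k'|\le2$, and such that $Q'-k$ has the sign of $t$ on $[-20,20]$. Let $T$ be smooth and concave, equal to the identity below $\Lambda Q(15)$ and constant above $\Lambda Q(16)$. Let $\chi$ increase from $0$ to $1$ on $[-14,-10]$, and let $\Delta\phi=1$ on $D$. Define
\begin{align*}
w&=1+\eps\chi(\tau)\,T\big(\Lambda Q(\tau)+v_0\big)-\delta\phi,\\
h&=\eps\Lambda k(\tau)+\eps k(\tau-12)+\delta'.
\end{align*}
Take $\Lambda$ large and $\eta,\eps,\delta,\delta'$ small. Then $|w-1|\le C\eps$ and $|\nabla w|^2\le C\eps^2(1+W)$. The middle term of $w$ is constant near $\partial D$, so $H_w>h$ there. By \eqref{eq:v0},
\begin{equation}\label{eq:w}
\begin{aligned}
-\Delta w&\ge\eps\big(10+W+\tfrac12\eta^{-1/5}1_{\mathcal Z}\big)&&\text{on }\{-10\le\tau\le14\},\\
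\Delta w&\le C\eps1_{\{-14\le\tau\le-10\}}-\delta&&\text{on }D.
\end{aligned}
\end{equation}
Let $\Omega\subset D$ be the bubble of Theorem \ref{thm:outer}, and $Y=\partial\Omega$. By Proposition \ref{prop:outer}, $\Omega$ is a ribbon domain and
\begin{equation}\label{eq:area}
|Y|\le(1+C\eps)\Phi.
\end{equation}

\begin{lemma}\label{lem:loc}
We have $\{\tau\le-2\}\subset\Omega$ and $Y\subset\{\tau<11\}$. The boundary of each component of $\Omega$ surjects on its fundamental group.
\end{lemma}

\begin{proof}
Let $E$ minimize $\mathcal A$ between two regular sublevels of $\tau$ close to $-5$ and $5$. Set $\kappa(t)=\int_{-6}^tk$. The divergence theorem gives $|\partial E|\ge(1-o(1))\Phi$ and
\[
\int_{E\cap\{\tau>-6\}}k(\tau)=\int_{\partial E}\kappa(\tau)\tau_\nu+o(\Phi).
\]
Compare $E$ with a sublevel of $\tau$ near $0$, and use $|v_0|\le C_0$. For small $\eps$ and large $i$ we get
\[
\int_{\partial E}\big(Q(\tau)-\kappa(\tau)+\kappa(0)\big)\le C_0\Phi/\Lambda.
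\]
The integrand is nonnegative, and bounded away from $0$ where $|\tau|\ge1$. So this part of $\partial E$ has area at most $C_0\Phi/\Lambda$. As $1/2\le w\le2$ and $h\le1$, the density estimate for quasiminimizers gives $|\partial E\cap B_{1/4}(x)|\ge c_0\Phi$ for $x\in\partial E$ with $|\tau(x)|\le4$. For large $\Lambda$, therefore, $\partial E$ misses the two slabs $\{3/2\le|\tau|\le5/2\}$. The inner slab lies in $E$ and the outer one in its complement, since otherwise $\partial E\cap\{|\tau|\ge1\}$ would carry the whole flux. Hence $\{\tau\le-2\}\cup(E\cap\{\tau\le2\})$ is trapped. This proves the first claim.

By \eqref{eq:stab1} and \eqref{eq:w}, every component of $Y$ meets $\{\tau\le1\}$. If one of them reached $\{\tau=11\}$, every point of $\{9\le\tau\le10\}$ would be within $5\theta$ of $Y$. In that region $W=0$, so $|H|\le1$. Then \eqref{eq:HK} gives $|Y|\ge4\Phi$, contradicting \eqref{eq:area}.

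Apply Proposition \ref{prop:outer} inside $\Omega$, with $h$ replaced by a constant smaller than $\delta'$. We get a possibly empty bubble $\Omega^-$ with $|\partial\Omega^-|\le2\Phi$. Each component of $\partial\Omega^-$ meets $\{\tau\le-10\}$ by \eqref{eq:stab1}, and so it lies in $\{\tau<-6\}$ by the argument just given. Every loop in $\Omega\setminus\Omega^-$ can be pushed to $Y$. Let $D'\supset\Omega^-$ be a domain from Proposition \ref{prop:buse} with boundary near $\{\tau=-4\}$. As $\pi_1(\partial D')\to\pi_1(D')$ is onto, every loop in $\Omega$ based on $Y$ can be pushed off $D'$, and then into $Y$.
\end{proof}

\subsection{The homology of the bubble is spherical}

\begin{proposition}\label{prop:sph}
For a suitable choice of the parameters, $H_2(Y;\R)$ is spanned by embedded spheres.
\end{proposition}

\begin{proof}
Suppose not. Then there is a harmonic $1$-form $\alpha$ on $Y$ with $\int_Y|\alpha|=\Phi$ and $\int_S*\alpha=0$ for every embedded sphere $S$.

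\medskip
\textbf{Step 1: $\alpha$ is almost parallel.} We claim that
\begin{equation}\label{eq:stern}
\int_Y\frac{|\nabla\alpha|^2}{|\alpha|}+R_Y|\alpha|\le0.
\end{equation}
Approximate $\alpha$ by harmonic forms $\alpha'$ with rational periods. Each is the differential of a circle-valued map, with levels $\Sigma_t$. Stern's inequality \cite{Stern} bounds the left side for $\alpha'$ by $4\pi\int\chi(\Sigma_t)\,dt$. Let $U$ be the union of the spherical components of regular levels. Such a component $S$ satisfies
\[
0<\int_S|\alpha'|=\int_S*(\alpha'-\alpha).
\]
So it is homologically nontrivial, and its area is at least a constant $a_Y>0$. The coarea formula gives $\int_U|\alpha'|^2\le\|\alpha'-\alpha\|_\infty\int_U|\alpha'|$, so $\int_U|\alpha'|\to0$. Since $a_Y\int\chi(\Sigma_t)\,dt\le2\int_U|\alpha'|$, Fatou's lemma proves \eqref{eq:stern}.

Insert $\xi=|\alpha|^{1/2}$ in \eqref{eq:stab2}, and use the refined Kato inequality $|\nabla|\alpha||^2\le\frac23|\nabla\alpha|^2$. By \eqref{eq:w} and Lemma \ref{lem:loc},
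\begin{equation}\label{eq:alpha}
\int_Y\frac{|\nabla\alpha|^2}{|\alpha|}+\Big(|\II|^2+\eps\big(1+W+\eta^{-1/5}1_{\mathcal Z}\big)\Big)|\alpha|\le C\eps\int_{Y\cap\{|\tau|\le1\}}|\alpha|.
\end{equation}
Here $C$ does not depend on $\eta$. We can therefore fix $\eta$ so that the integral of $|\alpha|$ over $(Y\cap\{|\tau|\le1\})\setminus\mathcal Z$ is at least $c\Phi$.

\medskip
\textbf{Step 2: $\alpha$ does not concentrate.} We claim that
\begin{equation}\label{eq:spread}
|\{|\alpha|\ge c_\eta\}|\ge c_\eta\Phi.
\end{equation}
Where the Gram matrix of a large chart is within $1/100$ of the identity, two of its components define a map $\pi:Y\to\R^2$ with Jacobian $J\ge1/2$. There are at most $C_\eta$ choices of chart and components. For each, let $G_0$ be the product of $|\alpha|$, a cutoff between $B_{r_0}(x_j)$ and $B_{2r_0}(x_j)$, and a cutoff in $J$ equal to $1$ for $J\ge1/2$ and to $0$ for $J\le1/4$. Fix a choice for which the integral of $G_0$ over $(Y\cap\{|\tau|\le1\})\setminus\mathcal Z$ is at least $c_\eta\Phi$.

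As $|\nabla_Y^2\pi|\le C_0(|\nabla^2f_j|+|\II|)$, the estimate \eqref{eq:alpha} gives
\[
\int_Y|\nabla G_0|+G_0|\nabla_Y^2\pi|\le C_\eta\Phi.
\]
Integrate by parts along the horizontal lifts of the coordinate fields of $\R^2$. This shows that the push-forward of the measure $G_0\,d\vol_Y$ under $\pi$ has a density $\varrho$ of total variation at most $C_\eta\Phi$. Hence $\|\varrho\|_{L^2(\R^2)}\le C_\eta\Phi$.

Let $s=\sigma\Phi$. For each small chart put
\[
a_j=\int_{Y\cap B_{2s}(x_j)}G_0,\qquad e_j=\int_{Y\cap B_{2s}(x_j)}s|\nabla G_0|+\big(1+s|\II|+s|\nabla^2f_j|\big)G_0.
\]
By \eqref{eq:alpha}, $\sum e_j\le C_\eta\Phi$. Given $L>0$, discard the charts with $e_j>La_j$ or $a_j>L\Phi s^2$. Those of the first kind carry $G_0$-mass at most $C_\eta\Phi/L$. Those of the second kind are mapped by $\pi$ into the set where the maximal function of $\varrho$ exceeds $c_0L\Phi$. So they carry mass at most $C_0\|\varrho\|_{L^2}^2/(L\Phi)\le C_\eta\Phi/L$.

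Let $Y'$ be the set of points of $Y$ lying in a remaining ball $B_s(x_j)$ whose Gram matrix at that point is within $1/100$ of the identity. For a large $L=C_\eta$ we have $\int_{Y'}G_0\ge c_\eta\Phi$. Where the Gram matrix is within $1/10$ of the identity, $f_j$ immerses $Y$ in $\R^4$ with a comparable metric and with mean curvature at most $C_0(|\II|+|\nabla^2f_j|)$. Apply the Michael--Simon inequality \cite{MS} to $G_0$, multiplied by cutoffs in space and in the Gram matrix. The contribution of the $j$-th chart to $\int_{Y'}G_0^{3/2}$ is at most
\[
C_0(e_j/s)^{3/2}\le C_0L^2(\Phi/s)^{1/2}a_j\le C_\eta a_j.
\]
Thus $\int_{Y'}G_0^{3/2}\le C_\eta\Phi$. Together with $\int_{Y'}G_0\ge c_\eta\Phi$ and $|Y|\le2\Phi$, H\"older's inequality gives \eqref{eq:spread}.

\medskip
\textbf{Step 3: extension to $\Omega$.} By Lemma \ref{lem:hom}, $\alpha$ is the pull-back of a closed form on $\Omega$. Solving a Dirichlet problem, we obtain such a form $\beta$ which is also coclosed. Let $N=\{-16<\tau<-3\}\subset\Omega$ and $m=\fint_N|\beta|$. We claim that
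\begin{equation}\label{eq:beta}
\int_\Omega\frac{|\nabla\beta|^2}{|\beta|}\le C(\sqrt\eps+\eps m)\Phi.
\end{equation}
For $\lambda>0$ put $\ell=(|\beta|^2+\lambda^2)^{1/2}$. Bochner's formula and the refined Kato inequality give $\Delta\ell\ge|\nabla\beta|^2/(4\ell)$. On $Y$ put $n=\beta(\nu)$, $a=(|\alpha|^2+\lambda^2)^{1/2}$ and $\vartheta=\operatorname{arsinh}(n/a)$. As $\alpha$ is coclosed on $Y$,
\[
\ell\,\ell_\nu=\langle\alpha,dn\rangle-\II(\alpha,\alpha)-Hn^2,\qquad\ell\,d\vartheta=dn-\frac na\,da.
\]
Using $n^2=\ell^2-a^2$ and $H+u_\nu=h$, we deduce
\[
\ell_\nu-u_\nu\ell\le\langle\alpha,d\vartheta\rangle-h\ell+|\nabla\alpha|+3|\II|a.
\]
We have $|\alpha|\vartheta^2\le C_0\ell$, and $\int_Y|\nabla w|^2|\alpha|\le C\eps^2\Phi$ by \eqref{eq:alpha}. Hence
\[
\int_Yw\langle\alpha,d\vartheta\rangle=-\int_Y\vartheta\langle\alpha,dw\rangle\le\eps\int_Y\ell+C\eps\Phi.
\]
Since $wh\ge\eps$ on $Y$, Green's identity yields
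\[
\int_\Omega w\Delta\ell\le C\eps\Phi+C_0\int_Y\big(|\nabla\alpha|+|\II|a\big)+\int_\Omega\ell\,\Delta w.
\]
Let $\lambda\to0$. The boundary integral is at most $C\sqrt\eps\,\Phi$ by \eqref{eq:alpha}, and the last one is at most $C\eps m\Phi$ by \eqref{eq:w}. This proves \eqref{eq:beta}.

\medskip
\textbf{Step 4: a second splitting direction.} Since $\int_Y\tau_\nu=\Phi$, \eqref{eq:area} gives $\int_Y|1-\tau_\nu|\le C\eps\Phi$. Let $f=\min\{|\beta|,1\}$, and let $\zeta$ be a function of $\tau$ increasing from $0$ to $1$ on $[-5,-4]$. As $|\beta|\ge|\alpha|$ on $Y$, \eqref{eq:spread} and \eqref{eq:beta} give
\[
(c_\eta-C\eps)\Phi\le\int_Yf\tau_\nu=\int_\Omega\langle\nabla(\zeta f),\nabla\tau\rangle\le C\big(m+(\sqrt\eps+\eps m)^{1/2}\big)\Phi.
\]
So $m\ge c_\eta$ for small $\eps$.

Let $\eps\to0$, with $i\to\infty$ sufficiently fast, and set $\omega=\beta/m$. By \eqref{eq:beta} and the Poincar\'e inequality for $|\omega|^{1/2}$, we have $|\omega|\to1$ in mean on $N$. Let $x$ be a point of $\gamma$ with $\tau(x)=-9$. The subharmonic function $|\omega|$ is bounded on $B_5(x)$, so $\fint_{B_5(x)}|\nabla\omega|^2\to0$. Since $\omega$ is coclosed on all of $\Omega$, its flux through the levels of $\tau$ in $N$ vanishes. The Poincar\'e inequality then gives $\langle\omega,d\tau\rangle\to0$ in mean on $B_4(x)$.

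Let $\hat N$ be the universal abelian cover of $B_5(x)$. On it $\omega$ has a primitive, which together with $\tau$ forms an $o(1)$-splitting map to $\R^2$ on a ball of radius $2$, by the covering lemma. The commutators in \eqref{eq:comm} lift to loops in $\hat N$ of length at most $\eps_G$, and they generate $G$. This contradicts Lemma \ref{lem:slice}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:one}}

The group $H_1(Y)$ is torsion-free. By Proposition \ref{prop:sph} and the prime decomposition, the components of $Y$ have the form $\Sigma_l\,\#\,k_l(S^1\times S^2)$, with $\Sigma_l$ homology spheres. By Proposition \ref{prop:top} i), $\pi_1(\Sigma_l)$ injects into $\pi_1(M\setminus\Omega)$. Apply Lemma \ref{lem:cross} to the latter group and to the necks lying further out. By the Margulis lemma, $\pi_1(\Sigma_l)$ is virtually nilpotent. Hence $\Sigma_l=S^3$, by Proposition \ref{prop:top} ii).

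Lemma \ref{lem:loc} and Proposition \ref{prop:top} iii) now show that $M\setminus\Omega$ is simply connected. But $\Omega\supset\Omega_*$, and every loop in $M\setminus\Omega_*$ can be pushed out of $\Omega$. So $\pi_1(M\setminus\Omega_*)$ is trivial, a contradiction. \qed

\section{Proof of Theorem \ref{thm:main}}

Suppose that $M$ has a cylindrical end $N\times[0,\infty)$. Then $N$ is a homology sphere with $\Ric\ge0$, so it is $S^3$ or $\mathsf P$. It bounds a smooth contractible manifold, so Rokhlin's theorem gives $N=S^3$. Thus $M$ is simply connected at infinity.

Otherwise $M$ contains a ribbon domain, by Theorem \ref{thm:ribbon}. One of Propositions \ref{prop:three}, \ref{prop:two} and \ref{prop:one} applies, and again $M$ is simply connected at infinity. By Freedman's theorem \cite[Corollary 1.2]{Freedman}, a contractible open $4$-manifold which is simply connected at infinity is homeomorphic to $\R^4$. \qed

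\end{document}
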